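\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bb}{\mathbf b}
\newcommand{\be}{\mathbf e}
\newcommand{\bff}{\mathbf f}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\bv}{\mathbf v}
\renewcommand{\thepart}{\Roman{part}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp bounds for one-sided testability of hypergraphs}
\author{Claude}
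\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an explicit removal lemma for every hereditary property of finite relational structures, giving a quantitative form of the testability theorems of R\"odl--Schacht and Austin--Tao. For properties of $k$-uniform hypergraphs defined by finitely many forbidden induced subhypergraphs, it gives sample complexity $A_k(O(1/\varepsilon))$, where $A_k$ is the $k$th function of the Ackermann hierarchy. For every $k\geq3$ we show that this is optimal, both in the level $k$ and in the order of the argument, even for adaptive testers with two-sided error. As applications, we prove the bound $A_k(O(\log(1/\varepsilon)))$ in the hypergraph removal lemma, as predicted by Moshkovitz and Shapira, and we determine the worst-case parameters in the container characterization of Carenini, Seth, and Yoshida.
\end{abstract}

\maketitle

\section{Introduction}

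\subsection{The dense relational model}

Fix a finite relational signature $\tau$ of maximum arity $k\geq2$, and write $a(R)$ for the arity of $R\in\tau$. The distance between two $\tau$-structures on the same $n$ vertices is
\[
d(\cA,\cA')=\frac1{|\tau|}\sum_{R\in\tau}\frac{|R^{\cA}\triangle R^{\cA'}|}{n^{a(R)}}.
\]
A structure is \textit{$\varepsilon$-far} from a property $\cP$ if no member of $\cP$ lies within distance $\varepsilon$ of it. Throughout, $0<\varepsilon<1$ and properties are invariant under isomorphism. We regard a $k$-uniform hypergraph, or \textit{$k$-graph}, as a structure with one symmetric $k$-ary relation. A property is \textit{hereditary} if it passes to induced substructures. It is \textit{finitely constrained} if it is defined by finitely many forbidden induced substructures. Being a $k$-graph is itself such a property.

\begin{defn}[One-sided sample complexity]
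For a hereditary property $\cP$, let $s_{\cP}(\varepsilon)$ be the least $s$ such that, in every structure $\varepsilon$-far from $\cP$, a uniformly random set of $s$ vertices induces a structure outside $\cP$ with probability at least $2/3$. If there are fewer than $s$ vertices, the sample consists of all of them.
\end{defn}

This number is always finite. For graphs, this was proved by Alon, Fischer, Krivelevich, and Szegedy \cite{AFKS} in the finitely constrained case and by Alon and Shapira \cite{AS08} in general. R\"odl and Schacht \cite{RS} proved it for hypergraphs, and Austin and Tao \cite{AT} for all signatures. Our subject is how large it can be.

\subsection{From containers to growth rates}

Carenini, Seth, and Yoshida \cite{CSY} showed that $s_{\cP}$ is polynomially equivalent to the parameters of an ordered container lemma for $\cP$. For graphs, Carenini and Seth \cite{CS} then showed that testing and distance estimation are polynomially equivalent. These theorems compare different measures of complexity without bounding any of them. One motivation given in \cite{CSY} is that regularity arguments for hypergraphs lead to Ackermann-type losses. This leaves open whether the losses come from the method or from the problem.

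Write $f^{(t)}$ for the $t$-fold iterate of $f$, and put
\[
A_1(x)=2^x,\qquad A_{j+1}(x)=A_j^{(x)}(1),
\]
with real arguments rounded down. Thus $A_2$ is the tower function and $A_3$ is the wowzer function.

For graphs, Conlon and Fox \cite{CF} proved the induced removal lemma with a bound $A_2(\varepsilon^{-O(1)})$. For general $k$, the proofs in \cite{RS,AT} are indirect and give no explicit bound, even for finitely constrained properties. Austin and Tao also identified an obstacle: the local repair used for graphs is impossible for $3$-graphs. Towsner \cite{Tow} remarks that his infinitary proof for ordered hypergraphs could be unwound, at the cost of a regularity lemma in uniformity $k+1$. The published lower bounds for finitely constrained properties come from Behrend-type constructions and are, to our knowledge, only quasipolynomial; see \cite{AS05} and the survey \cite{GS}. Our main theorem closes this gap.

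\begin{thm}[Complexity of finitely constrained properties]\label{thm:main}
Let $k\geq3$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item For every finitely constrained property $\cP$ in a signature of maximum arity $k$, there is $C$ such that $s_{\cP}(\varepsilon)\leq A_k(C/\varepsilon)$.
\item There are a finitely constrained property $\cP_k$ of $k$-graphs and $c>0$ such that, for all small $\varepsilon$, every $\varepsilon$-tester for $\cP_k$ makes at least $A_k(c/\varepsilon)$ edge queries. This holds even if the tester is adaptive, has two-sided error, and knows the number of vertices.
\end{enumerate}
In particular, $s_{\cP_k}(\varepsilon)=A_k(\Theta(1/\varepsilon))$.
\end{thm}

Here an $\varepsilon$-tester must accept members and reject $\varepsilon$-far inputs, each with probability at least $2/3$.

\subsection{Templates and entropy}

Part (i) follows from a theorem about all hereditary properties. To state it, we need two parameters, one of the input and one of the property.

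Let $\cA$ have vertex set $V$. For $j\leq k$ and $x\in V^j$, the \textit{pattern} $\chi_j(x)$ lists the truth values of $R(x_{f(1)},\dots,x_{f(a(R))})$ over all $R\in\tau$ and all surjections $f:[a(R)]\to[j]$. A structure on a linearly ordered set is the same as an arbitrary assignment of patterns to its increasing tuples of length at most $k$. The \textit{entropy} $h(\cA)$ is the Shannon entropy, in natural units, of $\chi_k(x)$ for uniform $x\in V^k$. It is bounded in terms of $\tau$.

\begin{defn}[Templates]
A \textit{template of size at most $M$} consists of label sets $\Lambda_1,\dots,\Lambda_k$ of size at most $M$, a linear order on $\Lambda_1$, a list of $j$ face maps $\Lambda_j\to\Lambda_{j-1}$ for each $j\geq2$, and a pattern $\rho(a)$ for each label $a$.

Assign a label in $\Lambda_j$ to each increasing $j$-tuple of a linearly ordered set, for all $j\leq k$. This array is \textit{coherent} if deleting the $i$th entry of a tuple applies the $i$th face map to its label. If the array is coherent and the vertex labels are nondecreasing, applying $\rho$ gives a structure \textit{generated} by the template.

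Let $\Psi_{\cP}(M)$ be the least $r\geq k$ such that every template of size at most $M$ that generates a structure outside $\cP$ generates one with at most $r$ vertices.
\end{defn}

The function $\Psi_{\cP}$ is an analogue of the one used for graphs in \cite{AS08}. It is finite because there are finitely many templates of each size. It is bounded when $\cP$ is finitely constrained.

\begin{thm}[Explicit removal for hereditary properties]\label{thm:upper}
For every signature $\tau$ of maximum arity $k\geq2$ there is an integer $C$ with the following property. Let $\cP$ be hereditary, and put
\[
D_1(x)=A_1^{(C)}\bigl(x+\Psi_{\cP}(x)\bigr),\qquad D_{j+1}(x)=D_j^{(x^2)}(x).
\]
If $\cA$ is $\varepsilon$-far from $\cP$ and $t=\lfloor Ch(\cA)/\varepsilon\rfloor+2$, then a uniformly random set of $D_{k-1}^{(t)}(\lceil1/\varepsilon\rceil)$ vertices induces a structure outside $\cP$ with probability at least $2/3$. If $\cP$ is finitely constrained, this sample size is at most
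\begin{equation}\label{eq:finite}
A_k\!\left(C_{\cP}\left(\frac{h(\cA)}{\varepsilon}+\log\frac2\varepsilon\right)\right).
\end{equation}
\end{thm}

The proof gives each tuple a coarse label and a fine label. The fine labels describe a random model of small samples, in which violations are rare. We draw fine representatives for the coarse labels from this model, and Ramsey's theorem turns them into a template. The template repairs the input, using an ordering of the vertices, which the local rules of \cite{AT} cannot do. The cost of the repair is linear in the entropy gap between the two labellings, and this accounts for the ratio $h(\cA)/\varepsilon$.

Representatives and Ramsey's theorem were used for graphs in \cite{AFKS,CF}. The fine labels come from the argument of Frieze and Kannan \cite{FK}. Entropy as a potential function appears in the work of Tao \cite{Tao} and Fox \cite{Fox}.

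\subsection{Matching constructions}

For Theorem~\ref{thm:main}(ii), we construct a hypergraph containing a long sequence of ever sparser relations. Local rules force every nearby hypergraph to retain each relation once it retains the previous one. We then forbid the last relation.

Two devices make this possible with finitely many rules. Flows in an expander let bounded rules certify that two long strings differ. The long code lets bounded rules of arity $j+1$ simulate arbitrary rules of arity $j$ over a very large alphabet. Each such simulation gains one level of the Ackermann hierarchy.

The induction on arity is modelled on the lower bound of Moshkovitz and Shapira \cite{MS} for hypergraph regularity, which by itself says nothing about removal. The flows are a finite form of the certificates of nonamenability of Block and Weinberger \cite{BW}. The long code is due to Bellare, Goldreich, and Sudan \cite{BGS}, and we decode it with the linearity test of \cite{BLR}, analysed as in \cite{BCHKS}.

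\subsection{Applications}

The first application concerns the ordinary hypergraph removal lemma of Gowers \cite{Gow} and Nagle, R\"odl, Schacht, and Skokan \cite{NRS,RSk}. For graphs, Fox \cite{Fox} reduced its bound to $A_2(O(\log(1/\varepsilon)))$. Moshkovitz and Shapira \cite[Section~1.1]{MS} noted that the known bounds for $k$-graphs are at least $A_k(\mathrm{poly}(1/\varepsilon))$, and predicted the following extension of Fox's theorem.

\begin{thm}[Hypergraph removal]\label{thm:removal}
For every $k\geq2$ and every $k$-graph $F$ with $f$ vertices and at least one edge, there is $C$ such that the following holds. If an $n$-vertex $k$-graph contains fewer than $n^f/A_k(C\log(2/\varepsilon))$ copies of $F$, then it can be made $F$-free by deleting at most $\varepsilon n^k$ edges.
\end{thm}

Together with Theorem~\ref{thm:main}(ii), this shows that induced removal for finite families is strictly harder than ordinary removal in every uniformity $k\geq3$. The second application, Corollary~\ref{cor:containers}, determines the worst-case size of the container parameters of \cite{CSY}.

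\subsection{Organization of the paper}

Part~I proves Theorem~\ref{thm:upper} and hence Theorem~\ref{thm:main}(i). Part~II, which is independent of Part~I, proves Theorem~\ref{thm:main}(ii). Part~III derives the applications.

\part{Upper bounds}

In this part, implied constants depend only on $\tau$. A quantity is \textit{elementary} in certain parameters if it is at most $A_1^{(O(1))}$ of their sum. We fix a structure $\cA$ on $V$.

\section{Coarse and fine labels}

\subsection{A random model}

A \textit{labelling} is a sequence of surjections $\alpha_j:V^j\to\Lambda_j$, for $j\in[k]$, such that $\alpha_j(x)$ determines $\chi_j(x)$ and the value of $\alpha_{j-1}$ on each face of $x$. Here a face is obtained by deleting one entry. The \textit{size} of the labelling is $\max_j|\Lambda_j|$. A labelling induces face maps on its label sets.

For a function $\beta_{j-1}$ on $V^{j-1}$, let $\partial\beta_{j-1}(x)$ list its values on the faces of $x\in V^j$; for $j=1$ the list is empty. We regard functions on $V^j$ as random variables under the uniform measure. For a tuple $x$ and a set $I$ of indices, $x_I$ is the corresponding subtuple.

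Suppose that $\beta_j:V^j\to\Gamma_j$ are surjections and that $\beta_j$ determines $\alpha_j$. We call the elements of $\Lambda_j$ \textit{coarse} labels and those of $\Gamma_j$ \textit{fine} labels, and write $\bar b$ for the coarse label determined by a fine label $b$. Let $P_j(\cdot\mid u)$ be the law of $\beta_j$ given $\partial\beta_{j-1}=u$, defined arbitrarily when this event is empty.

The \textit{model on $[r]$} is a random array $(b_I)$, indexed by the nonempty $I\subseteq[r]$ with $|I|\leq k$. In order of increasing $|I|$, we draw $b_I$ from $P_{|I|}(\cdot\mid b_{\partial I})$ with fresh randomness, where $b_{\partial I}$ lists the labels of the faces of $I$. For $r'\leq r$, its restriction to $[r']$ is the model on $[r']$.

\begin{lem}[Weak model]\label{lem:model}
Let $\alpha$ be a labelling of size at most $M$, let $r\geq k$, and let $0<\xi<1$. There are fine labellings $\beta_j$, with $|\Gamma_j|$ elementary in $M,r,1/\xi$, such that the following holds for each $j$. The law of $(b_I)_{|I|=j}$ in the model on $[r]$ is within total variation distance $\xi$ of the law of $(\beta_j(x_I))_{|I|=j}$ for uniform $x\in V^r$.
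\end{lem}

\begin{proof}
Put $\beta_k=\alpha_k$. Given $\beta_j$ with $j\geq2$, set $\zeta=\xi/(k2^r|\Gamma_j|^{2^r})$ and start from $\beta_{j-1}=\alpha_{j-1}$. Suppose that some $b\in\Gamma_j$ and $S_1,\dots,S_j\subseteq V^{j-1}$ violate
\begin{equation}\label{eq:cut}
\left|\E_x\bigl(1_{\beta_j(x)=b}-P_j(b\mid\partial\beta_{j-1}(x))\bigr)\prod_{i=1}^j1_{S_i}(x_{[j]\setminus\{i\}})\right|\leq\zeta.
\end{equation}
Then refine $\beta_{j-1}$ by these $j$ sets. By Cauchy--Schwarz and Pythagoras, the quantity $\sum_b\E P_j(b\mid\partial\beta_{j-1})^2\leq1$ increases by at least $\zeta^2$. Hence the process stops with $|\Gamma_{j-1}|\leq M2^{j/\zeta^2}$. By multilinearity, \eqref{eq:cut} then holds with any $[0,1]$-valued functions in place of the $1_{S_i}$.

Fix fine labels $(c_I)_{|I|=j}$. In $\E\prod_I1_{\beta_j(x_I)=c_I}$, replace the factors one at a time by $P_j(c_I\mid\partial\beta_{j-1}(x_I))$. Once the coordinates outside $I$ are fixed, every other factor depends on a proper subset of $I$. Thus each replacement costs at most $\zeta$. Summing over $(c_I)$, we see that applying the kernel $P_j$ to the true array of level $j-1$ gives the true array of level $j$ up to total variation $\xi/k$. The model is exact at level $1$, and kernels do not increase total variation, so the lemma follows by induction.
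\end{proof}

For $|I|=j$, it follows that the law of $(b_{\partial I},b_I)$ is within $\xi$ of that of $(\partial\beta_{j-1},\beta_j)$, since both are formed from their first component by $P_j$. In particular,
\begin{equation}\label{eq:coherent}
\Pr[(\bar b_I)\text{ is not coherent on }[r']]\leq2^{r'}\xi\qquad(r'\leq r).
\end{equation}

\subsection{Guided sampling}

Put $\lambda=M^{-4}$. Given a list $u$ of fine face labels and a coarse label $a\in\Lambda_j$, let $p$ be the $P_j(\cdot\mid u)$-probability that $\bar b=a$. A \textit{draw guided by $a$} is made as follows. With probability $p/\max\{p,\lambda\}$, draw $b$ from $P_j(\cdot\mid u)$ conditioned on $\bar b=a$. Otherwise draw it from $P_j(\cdot\mid u)$. The resulting law $Q$ satisfies
\begin{equation}\label{eq:guided}
\frac{1_{\bar b=a}}{\max\{p,\lambda\}}P_j(b\mid u)\leq Q(b)\leq\frac2\lambda P_j(b\mid u).
\end{equation}
Write $H$ for entropy. We call $(\alpha,\beta)$ \textit{$\gamma$-stable} if
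\begin{equation}\label{eq:stable}
H(\alpha_j\mid\partial\alpha_{j-1})-H(\alpha_j\mid\partial\beta_{j-1})\leq\gamma\qquad(2\leq j\leq k).
\end{equation}

\begin{lem}[Guided sampling succeeds]\label{lem:guided}
Let $\beta$ be given by Lemma~\ref{lem:model} with $\xi\leq\lambda$. Suppose that $(\alpha,\beta)$ is $\gamma$-stable and $M\geq1/\gamma$. Choose $x\in V^k$ uniformly, and generate $(b_I)_{\emptyset\neq I\subseteq[k]}$ as in the model, but with the draw of $b_I$ guided by $\alpha_{|I|}(x_I)$. Then, with probability $1-O(\gamma)$, we have $\bar b_I=\alpha_{|I|}(x_I)$ for every $I$.
\end{lem}

\begin{proof}
Let $\mu$ be the law of $\alpha_k$, and put $\ell(p)=-\log\max\{p,\lambda\}\in[0,4\log M]$. All expectations below refer to the unguided model on $[k]$. Let $a=\bar b_{[k]}$, let $p_I$ be the $P_{|I|}(\cdot\mid b_{\partial I})$-probability of the coarse label $\bar b_I$, and set
\[
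Y=\ell(\mu(a))-\sum_I\ell(p_I).
\]
Let $\cG$ be the event that $(\bar b_I)$ is coherent and $\mu(a)\geq\lambda$. Its complement has probability at most $M\lambda+(2^k+1)\xi=O(M^{-3})$.

Consider an array in $\cG$. If $\alpha_k(x)=a$, then coherence gives $\alpha_{|I|}(x_I)=\bar b_I$ for every $I$. By the first inequality in \eqref{eq:guided}, the success probability is therefore at least
\[
\E\left[1_{\cG}\frac{\mu(a)}{\prod_I\max\{p_I,\lambda\}}\right]
=\E[1_{\cG}e^{-Y}]\geq\E[1_{\cG}(1-Y)]\geq1-\E Y-O(M^{-2}).
\]
Each term of $Y$ is a bounded function of a single pair $(b_{\partial I},b_I)$, whose law is within $\xi$ of the true one. Truncating at $\lambda$ lowers the entropy of a distribution on at most $M$ points by at most $M\lambda$. Hence
\[
\E Y\leq H(\alpha_k)-\sum_IH(\alpha_{|I|}\mid\partial\beta_{|I|-1})+O(M^{-2}).
\]
The chain rule gives $H(\alpha_k)\leq\sum_IH(\alpha_{|I|}\mid\partial\alpha_{|I|-1})$. By stability, $\E Y\leq2^k\gamma+O(M^{-2})=O(\gamma)$.
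\end{proof}

\section{The removal theorem}

\subsection{Repair by a template}

A tuple $x\in V^r$ defines a structure $\cA_x$ on $[r]$, in which $I$ has pattern $\chi_{|I|}(x_I)$.

\begin{lem}[Repair]\label{lem:repair}
Let $\cP$ be hereditary, let $M\geq1/\gamma$, and put $r=\Psi_{\cP}(M)$. There is $\xi=\xi(M)\leq M^{-4}$, with $1/\xi$ elementary in $M,r$, for which the following holds. Let $\alpha$ be a labelling of size at most $M$ in which each vertex label has probability at most $2\gamma$, and let $\beta$ be given by Lemma~\ref{lem:model}. If $(\alpha,\beta)$ is $\gamma$-stable and $\Pr_{x\in V^r}[\cA_x\notin\cP]\leq\xi$, then $\cA$ is within distance $O(\gamma)$ of $\cP$.
\end{lem}

\begin{proof}
We first choose two numbers. Let $K'$ be so large that, whenever the $j$-subsets of $[K']$ are coloured with $2^{O(M)}$ colours for each $j\leq k$, some set of $M+r$ elements is homogeneous for all these colourings. By the Erd\H os--Rado bound \cite{ER}, we may take $K'$ elementary in $M,r$.

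Let $K=2MK'^22^{K'^M}$. For $m\leq M$, every subset of $[K]^m$ of density at least $1/2$ contains a product of $m$ sets of size $K'$. This is Erd\H os's box argument \cite{Erd}. By $m$ applications of Jensen's inequality, the product of $m$ random $K'$-tuples lies in the set with probability at least $2^{-K'^m}$, which exceeds the probability of a repeated entry.

Order $\Lambda_1$ arbitrarily, and order the set $\Lambda_1\times[K]$ of \textit{positions} lexicographically. A \textit{slot} is a pair $(p,a)$, where $a\in\Lambda_j$ and $p$ is an increasing $j$-tuple of positions whose first coordinates are the vertex labels of $a$. Faces of slots are slots. In order of increasing $j$, give each slot a fine label $b(p,a)$ by a draw guided by $a$, using the fine labels of its faces and fresh randomness. We claim that some outcome has the two properties below.

\smallskip
\noindent\textit{No small violation.}
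Let $r'\leq r$, let $p$ be an increasing $r'$-tuple of positions, and let $(a_I)$ be a coherent array of coarse labels on $[r']$ whose vertex labels match $p$. The patterns determined by the labels $b(p_I,a_I)$ form a structure on $[r']$. We require all these structures to belong to $\cP$.

In the unguided model on $[r]$, a coherent array is determined by its top level. Hence Lemma~\ref{lem:model} and \eqref{eq:coherent} show that the model gives a structure outside $\cP$ with probability at most $(2^r+2)\xi$. By heredity the same holds on $[r']$. By the second inequality in \eqref{eq:guided} and a union bound, our requirement fails with probability at most
\[
r(MK)^rM^{2^r}(2/\lambda)^{2^r}(2^r+2)\xi.
\]
Choose $\xi$ to make this equal to $1/4$.

\smallskip
\noindent\textit{Few changes.}
Call $x\in V^k$ \textit{transversal} if its vertex labels are strictly increasing. For $z\in[K]^{\Lambda_1}$, give $x_i$ the position $p_i=(\alpha_1(x_i),z_{\alpha_1(x_i)})$. Say that $z$ \textit{spoils} a transversal $x$ if, for some $I$, the slot $(p_I,\alpha_{|I|}(x_I))$ receives a fine label whose coarse label differs from $\alpha_{|I|}(x_I)$. For each $z$, Lemma~\ref{lem:guided} bounds the expected density of spoiled tuples in $V^k$ by $O(\gamma)$. By two applications of Markov's inequality, with probability at least $1/2$, at least half of all $z$ spoil a set of density $O(\gamma)$. Call these $z$ \textit{good}.

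\smallskip
Fix an outcome with both properties. Choose sets $Z_v\subseteq[K]$ of size $K'$, for $v\in\Lambda_1$, whose product consists of good vectors. Let $\pi(v,y)$ be the position whose first coordinate is $v$ and whose second coordinate is the $y$th smallest element of $Z_v$.

Let $y_1<\dots<y_j$ lie in $[K']$. If $a\in\Lambda_j$ has nondecreasing vertex labels $v_1,\dots,v_j$, then
\[
\bigl((\pi(v_1,y_1),\dots,\pi(v_j,y_j)),\,a\bigr)
\]
is a slot, and its fine label determines a pattern. Colour $\{y_1,\dots,y_j\}$ by the list of these patterns over all such $a$. Take a homogeneous set $W$ of size $M+r$, and let $\rho(a)$ be the common pattern obtained for $a$ from subsets of $W$. Define $\rho$ arbitrarily on the other labels. This gives a template of size at most $M$.

Every structure generated by this template on $r'\leq r$ vertices is one of the structures in the first property: use $r'$ increasing elements of $W$ to assign positions to its vertices. Hence it lies in $\cP$. By the definition of $\Psi_{\cP}$, every generated structure lies in $\cP$.

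Order $V$ so that $\alpha_1$ is nondecreasing, and give each increasing $j$-tuple $x$ the pattern $\rho(\alpha_j(x))$. The resulting structure $\cA'$ is generated, so $\cA'\in\cP$. To estimate the distance, choose $y_v\in W$ strictly increasing in $v\in\Lambda_1$, and define a good $z$ by $(v,z_v)=\pi(v,y_v)$. On every transversal not spoiled by $z$, the structures $\cA$ and $\cA'$ agree. A random $k$-tuple has a repeated vertex label with probability at most $k^2\gamma$, and otherwise is a permutation of a transversal. Thus $\cA$ and $\cA'$ agree on the vertices of a random $k$-tuple with probability $1-O(\gamma)$, and $d(\cA,\cA')=O(\gamma)$.
\end{proof}

\subsection{Reaching a stable pair}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $\gamma=\varepsilon/C_1$, where $C_1=C_1(\tau)\geq2$ is large enough that Lemma~\ref{lem:repair} gives distance at most $\varepsilon$. We take $C$ large in terms of $\tau$ and $C_1$. We may assume that $|V|$ exceeds the claimed sample size, since otherwise the sample is $\cA\notin\cP$.

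Split $V$ evenly into $\lceil1/\gamma\rceil$ parts. Initially, let $\alpha_j(x)$ record the parts containing the entries of $x$ and the patterns of all its subtuples. This labelling has size at most $M=D_1(\lceil1/\varepsilon\rceil)$, and $M\geq1/\gamma$. Write $h_j=H(\alpha_j\mid\partial\alpha_{j-1})$. Since $k\geq2$, the faces determine everything in $\alpha_k$ except $\chi_k$, so $h_k\leq h(\cA)$.

Given $\alpha$ and its size bound $M$, obtain $\beta$ from Lemma~\ref{lem:model} with $r=\Psi_{\cP}(M)$ and $\xi=\xi(M)$. If the pair is $\gamma$-stable, stop. Otherwise \eqref{eq:stable} fails for some $j\geq2$, and we make a \textit{step of level $j$}. Replace $\alpha_{j-1}$ by $\beta_{j-1}$. Then, for $i=j,\dots,k$ in turn, replace $\alpha_i$ by $(\alpha_i,\partial\alpha_{i-1})$. The result is a labelling of size at most $M|\Gamma_{j-1}|^{2^k}\leq D_1(M)$, and we replace $M$ by $D_1(M)$. A step of level $j$ decreases $h_j$ by more than $\gamma$ and does not increase $h_i$ for any $i>j$.

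Count stopping as one last step, of level $k$, which also replaces $M$ by $D_1(M)$. We claim that a run of steps of levels at most $j<k$, followed by one further step, takes $M$ to at most $D_j(M)$. For $j=1$ the run is empty. For $j\geq2$, we have $h_j\leq\log M$ at the start, so the run contains at most $(\log M)/\gamma\leq M^2-1$ steps of level $j$. Cutting after each of them gives at most $M^2$ pieces to which the claim for $j-1$ applies. This proves the claim.

There are at most $\lfloor h(\cA)/\gamma\rfloor+1$ steps of level $k$. The process therefore stops, at a stable pair whose size bound $M$ satisfies
\[
D_1(M)\leq s:=D_{k-1}^{(t)}(\lceil1/\varepsilon\rceil).
\]
Since $\cA$ is $\varepsilon$-far, Lemma~\ref{lem:repair} gives $\Pr[\cA_x\notin\cP]>\xi$. Also $|V|\geq s\geq D_1(M)\geq4r^2/\xi$, so at least a $\xi/2$-fraction of the $r$-subsets of $V$ induce structures outside $\cP$. A random $s$-set can be coupled to contain $\lfloor s/r\rfloor$ independent random $r$-sets. By heredity, it induces a member of $\cP$ with probability at most $(1-\xi/2)^{\lfloor s/r\rfloor}\leq1/3$.

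Finally, suppose that $\Psi_{\cP}$ is bounded. Note that
\begin{equation}\label{eq:ack}
A_j^{(m)}(x)\leq A_{j+1}(m+y)\qquad\text{whenever }x\leq A_{j+1}(y).
\end{equation}
We have $D_j\leq A_j^{(c_j)}$ for constants $c_j$ depending on $\cP$. This is clear for $j=1$. For the induction step, \eqref{eq:ack} gives $D_{j+1}(x)\leq A_{j+1}(c_jx^2+x)$, and a fixed polynomial is bounded by a fixed iterate of $A_{j+1}$. Applying \eqref{eq:ack} once more, with $y=\lceil\log_2(1/\varepsilon)\rceil$, gives \eqref{eq:finite}.
\end{proof}

Since $h(\cA)=O(1)$, the bound \eqref{eq:finite} proves Theorem~\ref{thm:main}(i).

\part{Lower bounds}

Fix $k\geq3$. In this part, constants depend only on $k$, and $[\cdot]$ applied to a statement denotes its truth value.

\section{Partite systems}

\subsection{Fields and imitations}

A \textit{system} has finitely many \textit{sorts}, which are disjoint nonempty finite sets of vertices. A \textit{point} is a choice of one vertex from each sort. Probabilities refer to a uniformly random point, and conditioning on a vertex $u$ means requiring the point to contain $u$.

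A \textit{field} is a function of the point with values in a declared finite alphabet. It depends only on the vertices in a declared nonempty set of sorts, its \textit{scope}, whose size is its \textit{arity}. The \textit{format} of a tuple of fields consists of the names of the sorts, the scopes, and the alphabets; it does not include the vertex sets. A tuple is \textit{tidy} if its fields of arity at least three are Boolean and have distinct scopes.

\begin{defn}[Imitation]
An \textit{imitation} of a tuple $\bff$ of fields is a tuple $\bff^*$, with the same vertex sets and format, such that every value taken by $\bff^*$ at a point is taken by $\bff$ at some point.
\end{defn}

Any implication between the values of the fields that holds at every point for $\bff$ also holds at every point for $\bff^*$. We call such an implication a \textit{rule}. An imitation restricts to an imitation of each subtuple. It \textit{retains} a binary Boolean field $R$ on a vertex set $U$ if $R^*(u,v)=1$ whenever $u,v\in U$ and $R(u,v)=1$.

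The rest of this section proves the following.

\begin{thm}[Partite construction]\label{thm:partite}
There are $c>0$ and a tidy format with arities at most $k$ such that, for every large integer $L$, some tuple $\bff$ in this format has a Boolean field $\omega$ with the following properties.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $\Pr[\omega=1]\leq1/A_k(L)$.
\item Every imitation with $\Pr[\bff^*\neq\bff]\leq c/L$ has $\omega^*=1$ at some point.
\end{enumerate}
\end{thm}

Put $\ell=\lceil\log_2\log_2L\rceil$ and $T=A_k(L)$, and define
\[
m_1=2\ell,\qquad m_{t+1}=2^{m_t},\qquad\Omega_t=(\Z/2^{m_t}\Z)^2,\qquad\Omega=\Omega_T,\qquad N=|\Omega|.
\]
By induction, $m_t\geq\ell A_2(t)$. For $t\leq T$, we view functions on $\Omega_t$ as functions on $\Omega$, and write $x\equiv_ty$ for congruence modulo $2^{m_t}$.

\subsection{Forcing a sparse relation}

By the theorem of Margulis and Gabber--Galil \cite{Mar,GG}, there are finitely many invertible affine maps of $\Z^2$ whose actions on $(\Z/n\Z)^2$ define graphs with edge expansion bounded below independently of $n$. Including inverses and repeating each map sufficiently often, we obtain a fixed list $g_1,\dots,g_d$ such that
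\begin{equation}\label{eq:expansion}
\sum_{i=1}^d|g_iA\setminus A|\geq10\min\{|A|,|\Omega_t\setminus A|\}\qquad(A\subseteq\Omega_t).
\end{equation}

\begin{lem}[Flows and sketches]\label{lem:flow}
Let $1\leq t\leq T$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If $B\subseteq\Omega_t$ has density at least $1/10$, there are $f_1,\dots,f_d:\Omega_t\to\{0,1\}$ such that
\[
1+\sum_i\bigl(f_i(x)-f_i(g_ix)\bigr)\leq10\,[x\in B]\qquad\text{for all }x.
\]
\item If $n\leq|\Omega_t|/100$, there are linear maps $\sigma_x:\F_2^n\to\F_2^2$, for $x\in\Omega_t$, such that $\{x:\sigma_x(w)=(1,1)\}$ is empty when $w$ has Hamming weight $|w|\leq1$, and has density at least $1/10$ otherwise.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), form a network with arcs of capacity $1$ from a source to every $x$, arcs $x\to g_ix$ of capacity $1$, and arcs of capacity $10$ from $B$ to a sink. A cut with source side $A$ has capacity $|A^c|+\sum_i|g_iA\setminus A|+10|A\cap B|$. By \eqref{eq:expansion}, this is at least $|A^c|+10|A|$ if $|A|\leq|A^c|$, and at least $10|B|$ otherwise. In either case it is at least $|\Omega_t|$, so an integral flow saturates the source. Let $f_i(x)$ be the flow on the arc $g_i^{-1}x\to x$. Conservation at $x$ gives the inequality.

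For (ii), let each $\sigma_x$ send each basis vector independently to a uniform element of $\{(0,0),(0,1),(1,0)\}$. A vector of weight $j$ is sent to $(1,1)$ with probability $\frac14(1-2\cdot3^{-j}+(-3)^{-j})$. This is $0$ for $j\leq1$ and at least $1/6$ for $j\geq2$. By Hoeffding's inequality, the failure probability is at most $2^n\exp(-2|\Omega_t|/225)<1$.
\end{proof}

A \textit{bank} consists of $2d+1$ sorts, each a copy of $\Omega$, with variables $x_0,x_1,\dots,x_d,x_1',\dots,x_d'$. Its \textit{frame of level $t$} consists of the $3d$ binary fields
\[
[x_i\equiv_tx_0],\qquad[x_i'\equiv_tg_ix_0],\qquad[x_i'\equiv_tx_i]\qquad(i\in[d]).
\]
All our systems contain the same two banks, and $\phi_t$ denotes their two frames of level $t$. A set of bank vertices is \textit{large} if it omits at most a fraction $\theta=1/(20d^2)$ of each bank sort.

Fix a bank. A \textit{near-equality of level $t$} is a field $R(u,v)=[\,|p(u)+q(v)|\leq1\,]$ on two sorts outside that bank, where $p,q$ take values in $\F_2^n$ and $n\leq|\Omega_t|/100$. Writing a bit twice forces exact agreement in that bit, so equalities are a special case. The \textit{sketches} of $R$ are the fields
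\[
S(u,x_0)=\sigma_{x_0}(p(u)),\qquad S'(v,x_0)=\sigma_{x_0}(q(v)).
\]
Its \textit{certificates} are Boolean fields $c_i(u,v,x_i)$ and $c_i'(u,v,x_i')$, for $i\in[d]$. They are \textit{valid} at a pair with $R(u,v)=0$ if $c_i(u,v,\cdot)=c_i'(u,v,\cdot)=f_i$, where the $f_i$ are given by Lemma~\ref{lem:flow}(i) for $B=\{x:S(u,x)+S'(v,x)=(1,1)\}$.

\begin{lem}[Forcing]\label{lem:force}
Let $R$ be a near-equality of level $t$, and let $Q$ be a Boolean field with the same scope. Suppose that the certificates are valid wherever $Q=1$ and $R=0$. Consider an imitation of $Q$, $R$, the sketches, the certificates, and the frame of level $t$, which retains the frame on a large set $U$. If $R(u,v)=Q^*(u,v)=1$ and
\[
\Pr_x[S^*(u,x)\neq S(u,x)]<\frac1{40},\qquad\Pr_x[S'^*(v,x)\neq S'(v,x)]<\frac1{40},
\]
then $R^*(u,v)=1$.
\end{lem}

\begin{proof}
There are two rules for points with $Q=1$ and $R=0$. If the field $[x_i'\equiv_tx_i]$ is $1$, then $c_i=c_i'$. If all the fields $[x_i\equiv_tx_0]$ and $[x_i'\equiv_tg_ix_0]$ are $1$, then
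\[
1+\sum_i(c_i-c_i')\leq10\,[S+S'=(1,1)].
\]
Suppose that $R^*(u,v)=0$, and suppress $u,v$ from the notation. Let $x\in\Omega$ be uniform. The first rule, at $x_i=x_i'=x$, gives $|\E c_i^*-\E c_i'^*|\leq2\theta$.

Apply the second rule at $x_0=x_i=x$ and $x_i'=g_ix$. These vertices all lie in $U$ except with probability $(2d+1)\theta$, and the inequality never fails by more than $d+1$. Taking expectations gives
\[
10\Pr[S^*+S'^*=(1,1)]\geq1-2d\theta-(2d+1)(d+1)\theta\geq\frac12.
\]
But $R(u,v)=1$, so $S+S'$ never equals $(1,1)$. The hypotheses then make the probability on the left less than $1/20$, a contradiction.
\end{proof}

To \textit{equip} a near-equality means to add its sketches, and certificates valid wherever $R=0$, over the first bank. Lemma~\ref{lem:force} then applies with $Q$ identically $1$.

For the frames themselves we need one set of certificates that serves all levels at once. Each of the $6d$ frame fields gives a sequence $R_1\geq R_2\geq\dots\geq R_T$. The field $R_{t+1}$ is an equality of $2m_{t+1}$ bits. Since $4m_{t+1}\leq4^{m_t}/100$, it is a near-equality of level $t$ over the opposite bank. For each pair $(u,v)$ there is at most one $t$ with $R_t(u,v)=1$ and $R_{t+1}(u,v)=0$. At that pair choose certificates valid for $R_{t+1}$, and set them to zero if there is no such $t$. Let $\Phi$ be the resulting tuple of ternary fields. It is tidy, and its format is fixed.

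\subsection{Bridges}

\begin{defn}[Bridge]
Let $1\leq t<t'\leq T$. Let $\bb$ be a tuple of fields, some of which are designated as \textit{data}; the designation is part of the format. We call $\bb$ an \textit{$\eta$-bridge from $t$ to $t'$} if the following holds for every imitation of $(\Phi,\phi_t,\phi_{t'},\bb)$ and every large set $U$. Let $\cE$ be the event that some data field differs from its imitation. If $\phi_t$ is retained on $U$, and
\[
\Pr[\cE]\leq\eta\qquad\text{and}\qquad\Pr[\cE\mid u]\leq\eta\quad\text{for all }u\in U,
\]
then $\phi_{t'}$ is retained on $U$.
\end{defn}

By Lemma~\ref{lem:force} with $Q=R_t$, the sketches of the $6d$ fields $R_{t+1}$, all designated as data, form a $\frac1{50}$-bridge from $t$ to $t+1$. We call these bridges \textit{basic}. They have arity two.

Bridges can be concatenated. If $\bb_i$ is an $\eta$-bridge from $t_{i-1}$ to $t_i$ for each $i\in[n]$, and all of them use the same sorts, then
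\[
(\bb_1,\dots,\bb_n,\phi_{t_1},\dots,\phi_{t_{n-1}}),
\]
with the data fields of all the $\bb_i$, is an $\eta$-bridge from $t_0$ to $t_n$. Neither $\eta$ nor $U$ deteriorates, but the total alphabet grows. The next lemma trades this growth for one unit of arity.

\begin{lem}[Compression]\label{lem:compress}
Let $\bb$ be an $\eta$-bridge from $t$ to $t'$ on a set $\mathcal S$ of $s$ sorts, including the banks. Suppose that its arities are at most $j$, where $j\geq2$, that the product of its alphabet sizes is at most $2^{m_t}$, and that $m_t\geq s+9$. Put $\eta'=\min\{\eta/3,2^{-s-10}\}$.

Then there is a tidy $\eta'$-bridge from $t$ to $t'$ with arities at most $j+1$, whose format depends only on $\mathcal S$ and $j$. It uses $\mathcal S$ and some new sorts, each a copy of $\F_2^N$. Every scope contains a new sort, and the scope of a data field contains exactly one.
\end{lem}

\begin{proof}
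Let $E$ be the family of nonempty subsets of $\mathcal S$ of size at most $j$. For $e\in E$, merge the fields of $\bb$ with scope $e$ into one field $q_e$, with alphabet $\Sigma_e$; if there are none, $\Sigma_e$ is a singleton. Write $\bq=(q_e)$ and $\bp=(\Phi,\phi_t,\phi_{t'})$. For each $\pi$ in the fixed alphabet of $\bp$, let
\[
\cN_\pi=\Bigl\{\nu\in\prod_e\Sigma_e:(\pi,\nu)\text{ is not a value of }(\bp,\bq)\Bigr\}.
\]
Write $\be_a$ for basis vectors. Let $M_e:\F_2^{\cN_\pi}\to\F_2^{\Sigma_e}$ be the linear map sending $\be_\nu$ to $\be_{\nu_e}$.

\smallskip
\noindent\textit{Construction.}
A vertex of a new sort stores a \textit{payload} in its initial coordinates. The fields we define ignore the remaining coordinates. The new sorts are:
\begin{itemize}
\item $Z_{e,1},Z_{e,2},Z_{e,3}$ for each $e$, with payload $y\in\F_2^{\Sigma_e}$;
\item $G_{e,0},G_{e,1}$ for each $e$, with payload $(y_1,y_2)\in(\F_2^{\Sigma_e})^2$;
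\item $P_{\pi,1},P_{\pi,2}$ for each $\pi$, with payload $(w,(r_e)_{e\in E})$, where $w\in\F_2^{\cN_\pi}$ and $r_e\in\F_2^{\Sigma_e}$.
\end{itemize}
The \textit{table} $T_{e,i}$ is the Boolean field with scope $e\cup\{Z_{e,i}\}$ whose value is the coordinate of $y$ indexed by $q_e$. Let $\mathbf 1$ be the all-one vector of $\F_2^{\Sigma_e}$. We also add binary fields expressing the following relations.
\begin{enumerate}[label=(R\arabic*)]
\item Between $Z_{e,1}$ and $Z_{e,2}$: the payloads are equal.
\item Between $G_{e,\kappa}$ and $Z_{e,i}$: the payload $y$ equals $y_1$, $y_2$, or $y_1+y_2+\kappa\mathbf 1$, for $i=1,2,3$ respectively.
\item Between $P_{\pi,i}$ and $Z_{e,i}$, for $i=1,2$: we have $y=r_e+M_ew$.
\item Between $P_{\pi,1}$ and $P_{\pi,2}$: the vectors $r_e$ agree, and the vectors $w$ differ in at most one coordinate.
\end{enumerate}
Each is a near-equality with $n\leq2^{s+2+m_t}\leq|\Omega_t|/100$, and we equip it at level $t$. The data fields are the tables and the sketches. Each pair of sorts carries at most one relation, so the assertions about the format hold.

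The following are rules.
\begin{enumerate}[label=(\alph*)]
\item If (R1) holds, then $T_{e,1}=T_{e,2}$.
\item If the three relations (R2) at $G_{e,\kappa}$ hold, then $T_{e,1}+T_{e,2}+T_{e,3}=\kappa$ in $\F_2$.
\item If $\bp=\pi$ and all relations (R3) and (R4) for $\pi$ hold, then $T_{e,1}=T_{e,2}$ for some $e$.
\end{enumerate}
Rule (c) is clear if the two vectors $w$ are equal. Otherwise they differ by $\be_\nu$ for some $\nu\in\cN_\pi$. Then $\nu\neq\bq$, and any $e$ with $\nu_e\neq q_e$ works.

Now take an imitation and a set $U$ satisfying the hypotheses in the definition of an $\eta'$-bridge, with error event $\cE$. Call a new vertex $z$ \textit{clean} if $\Pr[\cE\mid z]<1/40$. In each new sort, at most a fraction $\delta=40\eta'$ of the vertices are not clean. By Lemma~\ref{lem:force}, relations (R1)--(R4) are retained on the clean vertices.

\smallskip
\noindent\textit{Decoding.}
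Fix $e$ and an arbitrary choice $\bv_e$ of vertices from the sorts in $e$. Define $F_i(z)=(-1)^{T_{e,i}^*(\bv_e,z)}$ on $\F_2^N$, and pad payload vectors with zeros to view them in $\F_2^N$. Rule (a) gives $\Pr[F_1\neq F_2]\leq2\delta$.

Choose $z_1,z_2$ uniformly and independently, put $z_3=z_1+z_2+\kappa\mathbf 1$, and choose a random vertex of $G_{e,\kappa}$ with the matching payload. Each of these four vertices is uniform in its sort. Rule (b) gives
\[
\E\,(-1)^\kappa F_1(z_1)F_2(z_2)F_3(z_3)\geq1-8\delta.
\]
Expanding in characters and averaging over $\kappa\in\{0,1\}$, we obtain
\[
\sum_{\xi:\langle\xi,\mathbf 1\rangle=1}\widehat F_1(\xi)\widehat F_2(\xi)\widehat F_3(\xi)\geq1-8\delta.
\]
By Cauchy--Schwarz and Parseval, some $\xi$ in this sum has $|\widehat F_1(\xi)|\geq1-8\delta$. Thus $F_1$ agrees with one of $\pm(-1)^{\langle\xi,\cdot\rangle}$ outside a set of density $4\delta$. Since $\langle\xi,\mathbf 1\rangle=1$, there is $a\in\Sigma_e$ with $\xi_a=1$. Define $q_e^*(\bv_e)=a$. Then
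\begin{equation}\label{eq:decode}
\Pr_z[F_1(z)=F_2(z+\be_a)]\leq10\delta.
\end{equation}

\smallskip
\noindent\textit{The decoded fields form an imitation.}
Suppose that, at some point $\bv$ of the sorts $\mathcal S$, we have $\pi=\bp^*(\bv)$ and $\nu=\bq^*(\bv)\in\cN_\pi$. Choose $w$ and vertices $z_e\in Z_{e,1}$ uniformly and independently. Let $r_e$ be the payload of $z_e$ plus $M_ew$. Take the vertex $z_e+\be_{\nu_e}$ in $Z_{e,2}$, and take random vertices of $P_{\pi,1}$ and $P_{\pi,2}$ with payloads $(w,(r_e))$ and $(w+\be_\nu,(r_e))$.

These vertices satisfy (R3) and (R4), and each is uniform in its sort. Since $(2|E|+2)\delta+10|E|\delta<1$, by \eqref{eq:decode} there is an outcome in which all of them are clean and $T_{e,1}^*\neq T_{e,2}^*$ for every $e$. This contradicts rule (c). Hence $(\bp^*,\bq^*)$ is an imitation of $(\bp,\bq)$.

\smallskip
\noindent\textit{The decoded fields have few errors.}
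Suppose that $a=q_e^*(\bv_e)\neq q_e(\bv_e)$. The original tables satisfy $T_{e,1}(\bv_e,z)=T_{e,2}(\bv_e,z+\be_a)$ for all $z$. By \eqref{eq:decode}, one of these two tables has been changed for at least a third of the values of $z$. Thus $\Pr[\cE\mid\bv]\geq1/3$ whenever $\bq^*(\bv)\neq\bq(\bv)$. It follows that $\bq^*\neq\bq$ has probability at most $3\eta'\leq\eta$, both unconditionally and given any $u\in U$. Since $\bb$ is an $\eta$-bridge, $\phi_{t'}$ is retained on $U$.
\end{proof}

\begin{lem}[Long bridges]\label{lem:long}
For each $3\leq j\leq k$ there are $\eta_j>0$ and a format with arities at most $j$, both independent of $L$, with the following property. If $L$ is large and $1\leq t<t'\leq\min\{T,A_{j-1}(t)\}$, then there is an $\eta_j$-bridge from $t$ to $t'$ in this format, produced by Lemma~\ref{lem:compress}.
\end{lem}

\begin{proof}
For $j=3$, concatenate $t'-t\leq A_2(t)$ basic bridges. For $j>3$, put $t_0=t$ and $t_i=\min\{t',A_{j-2}(t_{i-1})\}$. Since $t'\leq A_{j-2}^{(t)}(1)$, this sequence reaches $t'$ within $t\leq A_2(t)$ steps. Concatenate the corresponding bridges given by the case $j-1$.

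In both cases the bridges use the same sorts, whose number is constant. The product of all the alphabet sizes is $2^{O(A_2(t))}$, which is at most $2^{\ell A_2(t)}\leq2^{m_t}$ for large $L$. Apply Lemma~\ref{lem:compress}.
\end{proof}

\subsection{Stacking the bridges}

No further arity is available, so we combine the last $L$ bridges by giving each a fraction $1/L$ of the new vertices.

\begin{proof}[Proof of Theorem~\ref{thm:partite}]
Put $t_i=A_k(i)$ for $0\leq i\leq L$, so that $t_0=1$, $t_L=T$, and $t_i=A_{k-1}(t_{i-1})$. Let $\bb_i$ be the $\eta_k$-bridge from $t_{i-1}$ to $t_i$ given by Lemma~\ref{lem:long}. By \textit{new} sorts we mean those introduced in the last compression.

Replace each new sort $Z$ by $Z\times[L]$, and call the second coordinate the \textit{layer}. Add three sorts $J,J^-,J^+$, each a copy of $[L]$, in which the layer of a vertex is the vertex itself. Add also a \textit{hub} sort, a copy of $\Omega_1$. The tuple $\bff$ consists of the following fields.
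\begin{enumerate}
\item The fields $\Phi$, $\phi_1$, and $\phi_T$.
\item A stacked bridge $\bb$. Each of its fields agrees with the corresponding field of $\bb_i$ when all its arguments from new sorts lie in layer $i$, and takes a default value otherwise.
\item Ternary fields $\phi^-(i,\cdot)=\phi_{t_{i-1}}$ for $i\in J^-$, and $\phi^+(i,\cdot)=\phi_{t_i}$ for $i\in J^+$.
\item The \textit{layer relations}: equality of layers between $J$ and each of $J^-$, $J^+$, and the new sorts, together with $[i^-=i^++1]$ between $J^-$ and $J^+$. They are equalities of $O(\log L)$ bits, and $|\Omega_1|\geq(\log_2L)^4$, so we may equip them at level $1$.
\item Unary fields marking $1\in J^-$ and $L\in J^+$. A further unary field, the \textit{tag}, assigns to $i\in J$ the set of values taken by $(\Phi,\phi_{t_{i-1}},\phi_{t_i},\bb_i)$. Its alphabet is fixed.
\item For each field $[p(u)=q(v)]$ of $\phi_1$, where $p,q:\Omega\to\Omega_1$, the \textit{hub fields} $[p(u)=y]$ and $[q(v)=y]$, with $y$ in the hub.
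\end{enumerate}
This format is tidy, has arities at most $k$, and is independent of $L$. Let $\omega$ be the field $[x_1\equiv_Tx_0]$ of the first bank. Then $\Pr[\omega=1]=1/N\leq1/T$, which is (i).

Let $c$ be a sufficiently small constant, and consider an imitation for which $\cE=\{\bff^*\neq\bff\}$ has probability at most $c/L$. Let $U$ be the set of bank vertices with $\Pr[\cE\mid u]\leq c/(\theta L)$. It is large by Markov's inequality. Since $|\Omega_1|\leq L$ and $c<\theta$, no hub field has been changed at a vertex of $U$. It is a rule that two matching hub fields equal to $1$ force the corresponding frame field to equal $1$. Hence $\phi_1$ is retained on $U$.

Again call a vertex clean if the conditional probability of $\cE$ is less than $1/40$. By Lemma~\ref{lem:force}, the layer relations are retained on clean vertices. All vertices of $J,J^-,J^+$ are clean, and so their unary fields are unchanged. In each layer of a new sort, at most a fraction $40c$ of the vertices are not clean. The rules involving the two marks and the successor relation give
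\begin{equation}\label{eq:chain}
\phi^{-*}(1,\cdot)=\phi_1^*,\qquad\phi^{+*}(i,\cdot)=\phi^{-*}(i+1,\cdot)\quad(i<L),\qquad\phi^{+*}(L,\cdot)=\phi_T^*.
\end{equation}

Fix $i\in[L]$. Define $\bb_i^*$ by restricting $\bb^*$ to layer $i$, after replacing each new vertex that is not clean by a fixed clean vertex of the same sort and layer. It is a rule that, when all the layer equalities hold, the value of $(\Phi,\phi^-,\phi^+,\bb)$ belongs to the set named by the tag. Hence
\[
\bigl(\Phi^*,\phi^{-*}(i,\cdot),\phi^{+*}(i,\cdot),\bb_i^*\bigr)
\]
is an imitation of $(\Phi,\phi_{t_{i-1}},\phi_{t_i},\bb_i)$.

Each data field has exactly one argument from a new sort. Restricting to layer $i$ therefore multiplies its error probability by at most $L$, and the replacement adds at most $40c$. So it errs with probability at most $c/\theta+40c$, both unconditionally and given any $u\in U$. There are boundedly many data fields, and thus the error conditions for an $\eta_k$-bridge hold when $c$ is small.

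By \eqref{eq:chain} and induction on $i$, the frame $\phi_T$ is retained on $U$. Since $\theta<1/2$, there are $x_0,x_1\in U$ that are equal as elements of $\Omega$. At this pair $\omega^*=1$, proving (ii).
\end{proof}

\section{From partite systems to testers}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textnormal{(ii)}]
We first encode the system of Theorem~\ref{thm:partite} as a hypergraph. Add a singleton sort with a unary field naming the set of values taken by $\bff$. Split each field of arity at most two into bits. Pad the scope of each Boolean field to size $k$ with singleton sorts used for no other purpose. By tidiness, and because $k\geq3$, all fields are now Boolean and have distinct scopes of size $k$. They define a $k$-graph $G_0$ with parts $V_1,\dots,V_s$, where $s$ is constant and every edge meets each part at most once.

A point, that is, a transversal of the parts, induces a $k$-graph on $[s]$. Call a $k$-graph on $[s]$ \textit{legal} if it encodes a set of values together with a member of that set in which $\omega=0$. This notion does not depend on $L$. Theorem~\ref{thm:partite} gives two facts.
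\begin{enumerate}[label=(\alph*)]
\item At most a fraction $1/A_k(L)$ of the transversals of $G_0$ are illegal.
\item A $k$-graph on the same parts with no illegal transversal differs from $G_0$ on more than a fraction $c/L$ of the transversals.
\end{enumerate}
For (b), note that agreement on a single transversal forces the named set to be correct. The hypergraph then encodes an imitation in which $\omega^*$ vanishes.

\smallskip
\noindent\textit{The property.}
Let $K$ be a set of $2s+k$ \textit{markers}. Let $\cF$ consist of all $k$-graphs on $[s]\sqcup K$ such that $K$ is complete, each $a\in[s]$ lies in exactly $a$ edges inside $K\cup\{a\}$, and $[s]$ is illegal. Let $\cP_k$ be the property of being a $k$-graph with no induced member of $\cF$.

Form $G_1$ from $G_0$ by adding a complete $k$-graph on $K$ and, for each $a\in[s]$, joining all vertices of $V_a$ to the same $a$ subsets of $K$ of size $k-1$. Its \textit{classes} are the parts $V_a$ and the individual markers; there are $w=3s+k$ of them. A \textit{blow-up} of $G_1$ replaces each vertex by a possibly empty set of clones, and each edge by all the corresponding sets of clones.

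We claim that every induced member of $\cF$ in a blow-up contains clones of an illegal transversal of $G_0$. A clique on $|K|$ vertices meets each class at most once, so it contains at least $s+k$ marker clones. Any other vertex of the clique would form at least $\binom{s+k}{k-1}>s$ edges with them, which a clone of a vertex of $G_0$ cannot do. Thus the clique consists of one clone of each marker. A further marker clone forms more than $s$ edges with this clique, whereas a clone from $V_a$ forms exactly $a$. Hence the vertex $a$ of the member of $\cF$ lies in class $a$, and the claim follows.

\smallskip
\noindent\textit{A far input.}
Set $L=\lfloor c/((s+1)w^k\varepsilon)\rfloor$. Let $G$ be a blow-up on $n$ vertices in which each class has $n/w$ vertices and the vertices of each part have equally many clones. Here $n$ may be arbitrarily large.

Suppose that $G^*\in\cP_k$ differs from $G$ in at most $\varepsilon n^k$ sets. Choose one random clone of each vertex of $G_1$, and identify the chosen clones with $V(G_1)$. Let $\zeta$ be the fraction of transversals $\bv$ of $G_0$ for which $\bv\cup K$ contains a changed set. We have $\E\zeta\leq w^k\varepsilon$, so fix a choice with $\zeta\leq w^k\varepsilon<1$.

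Then $K$ is complete in $G^*$, and at most a fraction $\zeta$ of each $V_a$ has a changed link in $K$. Replace each such vertex by a copy of an unchanged vertex of the same part. The resulting partite hypergraph has no illegal transversal, because $G^*\in\cP_k$. It differs from $G_0$ on at most a fraction $(s+1)\zeta\leq c/L$ of the transversals, contradicting (b). Thus $G$ is $\varepsilon$-far from $\cP_k$.

\smallskip
\noindent\textit{Indistinguishability.}
We use a blow-up argument in the spirit of \cite{AS04}. Suppose that a tester makes at most $q=A_k(L-1)$ queries. Put $m=100(kq)^2$ and take $n\geq m$. Consider two random inputs on $[n]$. The first is a random relabelling of $G$. For the second, choose independent uniformly random maps $[n]\to[m]\to V(G)$, and pull $G$ back along their composition.

The second input is a blow-up of $G_1$. By the claim and (a), it lies outside $\cP_k$ with probability at most $m^s/A_k(L)$. This is less than $1/100$ for large $L$, since $A_k(L)\geq2^q$.

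The tester inspects at most $kq$ vertices. Reveal their images in $G$ in order of first appearance. For either input, the images can be coupled to independent uniform vertices of $G$ with failure probability at most $(kq)^2/m=1/100$. The two acceptance probabilities therefore differ by at most $1/50$. But the first is at most $1/3$, and the second is at least $0.99\cdot2/3$. This contradiction proves the theorem, since $L-1=\Omega(1/\varepsilon)$.
\end{proof}

A sample of $s$ vertices can be read with at most $s^k$ queries, so the last assertion of Theorem~\ref{thm:main} follows from (i) and (ii).

\part{Applications}

\section{The hypergraph removal lemma}

Following Fox \cite{Fox}, we pass to a sparse union of edge-disjoint copies. Its entropy exceeds its distance from $F$-freeness by only a logarithmic factor.

\begin{proof}[Proof of Theorem~\ref{thm:removal}]
Let $F$ have $e$ edges, and suppose that $G$ cannot be made $F$-free by deleting $\varepsilon n^k$ edges. A maximal family of edge-disjoint copies of $F$ then has $\varepsilon'n^k$ members, where $\varepsilon/e<\varepsilon'<1$. Let $G'$ be their union, on the vertex set of $G$.

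The property $\cP$ of being an $F$-free $k$-graph is finitely constrained. Each of the chosen copies must lose an edge, so $G'$ has distance at least $k!\,\varepsilon'>\varepsilon'$ from $\cP$. A random $k$-tuple is an edge of $G'$ with probability $k!\,e\varepsilon'$. Hence
\[
h(G')=O_F\bigl(\varepsilon'\log(2/\varepsilon')\bigr).
\]
By \eqref{eq:finite}, a random set of $s\leq A_k(O_F(\log(2/\varepsilon)))$ vertices contains a copy of $F$ in $G'$ with probability at least $2/3$. A fixed copy lies in the sample with probability at most $(s/n)^f$, also when $s>n$. Thus $G$ contains at least $\frac23(n/s)^f$ copies of $F$. Increasing the constant in the argument of $A_k$ absorbs the power $f$ and the factor $2/3$.
\end{proof}

\section{Ordered containers}

A hereditary property $\cP$ admits an $(\varepsilon,\eta,N,q)$-\textit{ordered container lemma} \cite{CSY} if the following holds in every $\varepsilon$-far structure on $n\geq N$ vertices. Each vertex set inducing a member of $\cP$ contains an ordered tuple of at most $q$ distinct vertices, and lies inside a set of at most $(1-\eta)n$ vertices determined by that tuple.

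\begin{cor}[Worst-case container parameters]\label{cor:containers}
Let $k\geq3$. Every finitely constrained property in a signature of maximum arity $k$ admits ordered container lemmas with $\max\{N,q,1/\eta\}\leq A_k(O(1/\varepsilon))$. For $\cP_k$ and small $\varepsilon$, every ordered container lemma has $\max\{N,q,1/\eta\}\geq A_k(\Omega(1/\varepsilon))$.
\end{cor}

\begin{proof}
By \cite[Theorem~4.4]{CSY}, sample complexity $s$ gives parameters $N=s$, $q=s-1$, and $\eta=2/(3s)$. Conversely, parameters $(\eta,N,q)$ give sample complexity
\[
O\!\left(\max\left\{N,\frac{q+1}{\eta}\log\left(\frac{q+1}{\eta}+2\right)\right\}\right).
\]
Both assertions now follow from Theorem~\ref{thm:main}.
\end{proof}

\end{document}
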